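# Future complete solutions to the translation-symmetric Einstein equations with large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the vacuum Einstein equations with one spacelike translational Killing field and, more generally, the 2+1 dimensional Einstein–wave map system. We prove future causal geodesic completeness for asymptotically flat data of short pulse type. No rotational symmetry is assumed, and the deficit angle can be any number in $(0,2\pi)$. The only restriction on the profile is a spectral condition for a Hill operator, which, apart from a borderline case, is necessary for asymptotic flatness. The proof treats the thin layer carrying the energy separately from its future, where we use an energy estimate on hyperboloids.

**Keywords:** Einstein equations, translational Killing field, short pulse initial data, hyperboloidal foliation

**Mathematical Subject Classification:** 83C05, 35Q76, 35L72

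## 1 Introduction

### 1.1 Model problem and main result

Let $(\mathcal N,G)$ be an $n$-dimensional Riemannian manifold. We work in a chart with $G_{IJ}(0)=\delta_{IJ}$ and Christoffel symbols $\Gamma$, and write $\langle\cdot,\cdot\rangle$ for $G(\phi)$. The Einstein–wave map system for a 2+1 dimensional Lorentzian metric $g$ and a map $\phi$ into $\mathcal N$ is

$$
\mathrm{Ric}_{ab}=2\langle\partial_a\phi,\partial_b\phi\rangle,\qquad \Box_g\phi+g^{ab}\Gamma(\partial_a\phi,\partial_b\phi)=0. \tag{1.1}
$$

We call $G=(d\phi^1)^2+e^{-4\phi^1}(d\phi^2)^2$ the *vacuum case*. In this case, on a simply connected spacetime, (1.1) is equivalent to the vacuum Einstein equations for the $z$-independent 3+1 dimensional metric

$$
\mathbf g=e^{-2\psi}g+e^{2\psi}(dz+A)^2,\qquad \psi=\phi^1,\qquad dA=2e^{-4\psi}*_gd\phi^2; \tag{1.2}
$$

see [20].

An initial data set on $\mathbb R^2$ consists of a metric $h$, a second fundamental form $K$, and the value $\phi_0$ and normal derivative $\phi_1$ of $\phi$. They are subject to the constraints

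$$
\tfrac12R_h+\det{}_hK=|\phi_1|^2+|d\phi_0|_h^2,\qquad \operatorname{div}_hK-d\operatorname{tr}_hK=2\langle\phi_1,d\phi_0\rangle. \tag{1.3}
$$

The models at infinity are the flat cones [10]

$$
g_{\alpha,J}=-(dt+J\,d\vartheta)^2+dr^2+\Big(\frac{\alpha r}{2\pi}\Big)^2d\vartheta^2,\qquad \vartheta\in\mathbb S^1=\mathbb R/2\pi\mathbb Z. \tag{1.4}
$$

We call a data set *asymptotically flat with deficit angle $2\pi-\alpha$* if, outside a compact set, $\phi_0=\phi_1=0$ and $(h,K)$ is induced on a slice $\{t=\mathrm{const},\ r>R\}$ of (1.4). The deficit angle is the total energy. It is invariant under scaling, and $2\pi$ is its natural upper bound [3].

Andersson, Gudapati and Szeftel [1] conjectured that asymptotically flat solutions in the vacuum case are geodesically complete. We prove the future part of this statement for a class of large data with no further symmetry.

Let $\mathbb H$ be the hyperbolic plane, with metric $\gamma=d\rho^2+\sinh^2\!\rho\,d\theta^2$. Fix $L>0$ and a *profile* $f=(f_0,f_1)$, where $f_0,f_1\in C_c^\infty((0,L)\times\mathbb S^1;\mathbb R^n)$. For small $\delta>0$ put $\rho_0=\log(1/\delta)$, $\rho_1=\rho_0+L$, and

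$$
\phi_0=\delta f_0(\rho-\rho_0,\theta),\qquad \phi_1=\delta f_1(\rho-\rho_0,\theta). \tag{1.5}
$$

The outgoing energy per unit angle is measured by

$$
m(\theta)=\frac12\int_0^Le^{2s}|f_1-\partial_sf_0|^2(s,\theta)\,ds .
$$

Let $\lambda(m)$ be the lowest periodic eigenvalue of $-\partial_\theta^2+\frac14(m-1)$. Let $\mathcal D(m)$ be the trace of the monodromy matrix of Hill's equation

$$
y''+\tfrac14(1-m)y=0. \tag{1.6}
$$

**Theorem 1.1.** *Let $f$ be any profile with $m\not\equiv0$, and let $0<\mu<\frac12$. There is $\delta_0>0$ such that the following hold for $0<\delta<\delta_0$.*

*(i) There is a smooth solution $(h,K)$ of (1.3) on $\mathbb H$, with matter data (1.5) and with $h=K=\gamma$ for $\rho\le\rho_0$, which has a future causally geodesically complete development. On this development $g=-d\tau^2+h_\tau$, $1\le\tau<\infty$, and*

$$
|\phi|+\tau|\partial_\tau\phi|+\tau|d\phi|_{h_\tau}\le C\delta^{1/2}\tau^{-\mu}.
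$$

*(ii) If $\lambda(m)<0$, these data can be modified, outside a disc containing the pulse, into an asymptotically flat data set whose maximal globally hyperbolic development is future causally geodesically complete. Its deficit angle is $2\pi-\alpha$, where*

$$
\alpha=2\arccos\big(\tfrac12\mathcal D(m)\big)+O(\delta)\in(0,2\pi).
$$

*(iii) If $\lambda(m)>0$, no modification by data with $\phi_0=\phi_1=0$ outside $\{\rho\le\rho_1\}$ is asymptotically flat.*

*In the vacuum case, the completeness statements also hold for the 3+1 dimensional metric (1.2).*

**Corollary 1.2.** *(a) Let $f$ be any profile with $m\not\equiv0$, and let $\alpha\in(0,2\pi)$. For every sufficiently small $\delta$, some multiple $cf$ produces a future complete asymptotically flat solution with deficit angle exactly $2\pi-\alpha$.*

*(b) Fix $f$ and $\delta$ as in Theorem 1.1(ii), and fix $\rho_2\ge\rho_1$. Consider a solution of (1.3) on $\{\rho\le\rho_2+2\}$ with $\phi_0=\phi_1=0$ for $\rho\ge\rho_2$, which is sufficiently $C^\infty$-close to the data in Theorem 1.1(i). Then its restriction to $\{\rho\le\rho_2+1\}$ extends to an asymptotically flat data set with future complete development.*

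**Remark 1.1.** The data (1.5) form a short pulse. For $\rho\le\rho_0$ the slice is the hyperboloid $(t,r)=(\cosh\rho,\sinh\rho)$ of Minkowski space. After all lengths are multiplied by $2\delta$, the pulse lies at $r\sim1$, has width $\bar\delta=\delta^2$ in $t-r$, and has amplitude $\bar\delta^{1/2}$. In the notation $\bar\delta^{1-\kappa}$ of [11] this is the endpoint $\kappa=\frac12$, at which the energy does not tend to zero.

**Remark 1.2.** The condition $\lambda(m)<0$ holds whenever the mean of $m$ is less than $1$. For constant $m<1$, the limiting angle is $\alpha=2\pi\sqrt{1-m}$. The dependence on $\theta$ is free, so the energy may, for instance, be carried by several separated beams. By (iii), the condition comes from the constraints and not from the evolution.

**Remark 1.3.** We do not prove the conjecture of [1] for general data, and we say nothing about the past of our solutions. The asymptotically flat slice is hyperboloidal where it crosses the pulse.

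### 1.2 Brief history and relevant results

The published global results for asymptotically flat solutions of (1.1) assume either a second symmetry or small data.

With a rotational symmetry, the Einstein–Rosen waves are explicit large solutions; see [2]. Berger, Chruściel and Moncrief [4] treated large cylindrical waves with both polarizations. Andersson, Gudapati and Szeftel [1] treated large equivariant data.

Without a second symmetry, Huneau [14] proved the stability of Minkowski space for small compactly supported scalar field data, and observed that her proof extends to the unpolarized case. For data of size $\varepsilon$ the deficit angle there is $O(\varepsilon^2)$. Theorem 1.1 reaches every deficit angle, with arbitrary angular dependence. The deficit angle is determined by a holonomy, so it cannot be made small by choosing another slice.

For compact spatial sections, future completeness near expanding flat solutions is due to Choquet-Bruhat and Moncrief [7] and Choquet-Bruhat [5]. Wang and Yuan [21] proved the stability of the open Milne spacetime in 3+1 dimensions using Gaussian coordinates. Luk and Oh [17] proved the stability of large dispersive solutions that are asymptotically flat in 3+1 dimensions. Metrics of the form (1.2) do not belong to that class.

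Short pulse data were introduced by Christodoulou [8]. Global existence for outgoing pulses was proved by Miao, Pei and Yu [19] for semilinear equations in three space dimensions, and by Ding, Xin and Yin [12] for quasilinear equations in four space dimensions. Our starting point is the work of Ding, Dong and Xu [11] on semilinear null form systems in two space dimensions.

### 1.3 Major challenges

Waves in two space dimensions decay only like $t^{-1/2}$, and the source of the Einstein equations contains the square of the derivative transversal to the outgoing cones. When the energy is of order one, the exterior geometry therefore differs from Minkowski space by an amount of order one for all time. A perturbative argument in wave coordinates does not apply.

In addition, the data are not free. We must solve (1.3) across a pulse of large energy, determine the cone that it produces, and join this cone to the dynamical region.

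### 1.4 Novel ideas and outline of the proof

**A model computation.** Consider a linear wave $\phi\approx r^{-1/2}F(t-r,\theta)$, with $F$ supported in $1\le t-r\le2$. Restrict it to the hyperboloid $t^2-r^2=\tau^2$, rescaled to be $\mathbb H$. It has size $\tau^{-1}$ and lives on a ring of width $\sim1$ and length $\sim\tau$. Its unweighted Sobolev norms on $\mathbb H$ are thus $O(\tau^{-1/2})$, however large its energy is.

**Outline of the proof.** The idea we take from [11] is to analyze the thin layer containing the pulse by itself, and to pass what it leaves behind, which is small, to an energy argument on hyperboloids [16]. The computation above suggests letting the first hyperboloid cross the layer. The analysis of the layer then reduces to the constraints.

**Part I: The layer.** We write (1.3) as curvature equations for a Poincaré connection, a point of view due to Witten [22]. In a radial gauge they become ordinary differential equations, which are regular at $\delta=0$. The resulting data are locally $O(\delta)$-close to a hyperboloid, although their holonomy is far from trivial.

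**Part II: The future of the hyperboloid.** In a parallel frame, all geometric quantities obey transport equations with quadratic sources. We measure them in uniformly local norms, which do not detect the holonomy. The matter field decays because of the spectral gap of $\mathbb H$. Corrected energies of this type appear in [7], the Gaussian gauge is used in [21], and the frame reduction follows Friedrich [13].

**Part III: The exterior.** The holonomy is given by the monodromy of a small perturbation of (1.6). Hill's equation plays a similar role for asymptotically hyperbolic surfaces in [9]. When the holonomy is a rotation, we embed the end of the hyperboloid in a cone and attach a flat region below it.

### 1.5 Organisation of the paper

Section 2 collects the tools. Sections 3, 4 and 5 carry out Parts I, II and III. Theorem 1.1 and Corollary 1.2 are proved at the end of Section 5.

## 2 Preliminaries

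Indices $a,b,\dots$ run over $0,1,2$ and are moved with $\eta=\operatorname{diag}(-1,1,1)$. Indices $i,j$ run over $1,2$. Repeated indices are summed, and $\epsilon_{012}=1$. Implicit constants may depend on $f$, $L$, $\mu$, the target and the number of derivatives, but not on $\delta$, $\varepsilon$ or time.

### 2.1 Analysis on the hyperbolic plane

In horospherical coordinates $\gamma=(dx^1)^2+e^{2x^1}(dx^2)^2$. The orthonormal frame $X_1=\partial_1$, $X_2=e^{-x^1}\partial_2$ is invariant under a transitive group of isometries. We identify a one-form $q$ with its components $q_i=q(X_i)$, so that $\operatorname{div}q=X_iq_i+q_1$. Since $\operatorname{div}X_1=1$, we have $\int u^2=-2\int uX_1u$, and hence

$$
\|u\|_{L^2}\le2\|du\|_{L^2}. \tag{2.1}
$$

The spaces $C^k$ and $H^k$ are defined with the $X_i$. The $H^4_{\rm ul}$ norm is the supremum of the $H^4$ norms over unit discs. Sobolev's inequality on unit discs shows that $H^4_{\rm ul}$ is an algebra contained in $C^2$. Summing over a uniformly locally finite cover by such discs gives, for $k\le4$ and $|\beta|\le4$,

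$$
\|bu\|_{H^k}\lesssim\|b\|_{H^4_{\rm ul}}\|u\|_{H^k},\qquad \|[X^\beta,b]u\|_{L^2}\lesssim\|b\|_{H^4_{\rm ul}}\|u\|_{H^3}. \tag{2.2}
$$

Let $\Delta\le0$ be the Hodge Laplacian on functions and one-forms, and let $\Lambda=(1-\Delta)^2$. Then $\Lambda$ commutes with $d$ and $\operatorname{div}$, and elliptic regularity gives $\|\Lambda u\|_{H^k}\approx\|u\|_{H^{k+4}}$. On one-forms, $\Lambda$ acts on components as the scalar operator plus an operator of order three with constant coefficients in the $X_i$.

### 2.2 The structure equations

Let $\sigma^a$ be an orthonormal coframe with dual frame $e_a$ and connection forms $\omega_{ab}=-\omega_{ba}$. We write $k^i=\omega^i{}_0$ and $w=\omega^2{}_1$. Given $\phi$ and $\mathbb R^n$-valued functions $\Phi_a$, set

$$
\Theta_{ab}=2\langle\Phi_a,\Phi_b\rangle-\eta_{ab}\langle\Phi^c,\Phi_c\rangle,\qquad \Omega_{ab}=\tfrac12\epsilon_{abe}\epsilon_{cdf}\Theta^{ef}\,\sigma^c\wedge\sigma^d .
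$$

In three dimensions, $\Omega$ is the curvature form whose Einstein tensor is $\Theta$. The first equation in (1.1) is therefore equivalent to $d\phi=\Phi_a\sigma^a$ together with

$$
d\sigma^a+\omega^a{}_b\wedge\sigma^b=0,\qquad d\omega^a{}_b+\omega^a{}_c\wedge\omega^c{}_b=\Omega^a{}_b. \tag{2.3}
$$

Written out, (2.3) reads

$$
\begin{aligned}
&d\sigma^0+k^i\wedge\sigma^i=0, && dk^1-w\wedge k^2=\Omega_{10},\\
&d\sigma^1+k^1\wedge\sigma^0-w\wedge\sigma^2=0, && dk^2+w\wedge k^1=\Omega_{20},\\
&d\sigma^2+k^2\wedge\sigma^0+w\wedge\sigma^1=0, && dw+k^2\wedge k^1=\Omega_{21}.
\end{aligned}\tag{2.4}
$$

These equations also make sense for forms on a surface.

**Lemma 2.1.** *Suppose that $\sigma^a,\omega^a{}_b,\phi_0,\Phi_a$ satisfy (2.3) and $d\phi_0=\Phi_a\sigma^a$ on a surface, and that $h=\eta_{ab}\sigma^a\sigma^b$ is positive definite. Let $N^a$ be the future unit vector with $N_a\sigma^a=0$. Then*

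$$
h,\qquad K=(dN^a+\omega^a{}_bN^b)\otimes\sigma_a,\qquad \phi_0,\qquad \phi_1=N^a\Phi_a
$$

*solve (1.3). Conversely, a solution of (1.3) and an orthonormal coframe $\sigma^1,\sigma^2$ for $h$ determine such forms with $\sigma^0=0$.*

*Proof.* Everything is covariant under pointwise Lorentz transformations, so we may assume $N=(1,0,0)$ and $\sigma^0=0$. The left column of (2.4) then says that $K=k^i\otimes\sigma^i$ is symmetric and that $w$ is the Levi-Civita form of $h$. Evaluated on $(e_1,e_2)$, the right column becomes

$$
\nabla_1K_{12}-\nabla_2K_{11}=\Theta_{02},\qquad \nabla_1K_{22}-\nabla_2K_{12}=-\Theta_{01},\qquad \tfrac12R_h+\det{}_hK=\Theta_{00}.
$$

This is (1.3). ∎

### 2.3 Hill's equation

**Lemma 2.2.** *Let $m\ge0$ be smooth and periodic, with $m\not\equiv0$.*

*(a) If $\lambda(m)$ is negative, zero or positive, then $|\mathcal D(m)|<2$, $\mathcal D(m)=2$ or $\mathcal D(m)>2$, respectively.*

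*(b) A nonzero solution of (1.6) with $y(0)=0$ has no zero in $(0,2\pi]$.*

*(c) $\lambda(c^2m)>0$ for large $c$.*

*Proof.* We use the oscillation theorem [18, Theorem 2.1]. It states that the discriminant exceeds $2$ below the lowest periodic eigenvalue, equals $2$ at it, and lies in $(-2,2)$ between it and the lowest antiperiodic eigenvalue. For $m=0$ the lowest antiperiodic eigenvalue is $0$. Eigenfunctions have isolated zeros, so for our $m$ it is positive. This proves (a).

If $y(\theta_1)=0$ with $0<\theta_1\le2\pi$, then $\int_0^{\theta_1}y'^2=\frac14\int_0^{\theta_1}(1-m)y^2$. Wirtinger's inequality forces $\theta_1=2\pi$ and $my^2\equiv0$, which is impossible. This proves (b).

Suppose (c) fails. As $c\to\infty$, a subsequence of the normalized ground states converges uniformly, and weakly in $H^1$, to some $y$ with $\int y^2=1$, $\int y'^2\le\frac14$ and $my^2\equiv0$. Thus $y$ vanishes on an arc. This contradicts Wirtinger's inequality on the complementary arc. ∎

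## 3 The constraint equations across the pulse

On $\{\rho\ge\rho_0\}$ we look for a solution of (2.4) of the form

$$
\begin{aligned}
&\sigma^0=u^0d\theta,\qquad \sigma^1=d\rho+u^1d\theta,\qquad \sigma^2=u^2d\theta,\\
&k^1=d\rho+v\,d\theta,\qquad w\pm k^2=e^{\pm\rho}P_\pm\,d\theta .
\end{aligned}\tag{3.1}
$$

The hyperboloid $h=K=\gamma$ corresponds to $u^0=u^1=v=0$, $u^2=\sinh\rho$, $P_\pm=1$. As long as $u^2>|u^0|$, the metric $h$ is positive definite and

$$
N=\frac{(u^2,0,u^0)}{\sqrt{(u^2)^2-(u^0)^2}}.
$$

We define $\Phi_a$ by the nonsingular linear system

$$
\Phi_1=\partial_\rho\phi_0,\qquad u^a\Phi_a=\partial_\theta\phi_0,\qquad N^a\Phi_a=\phi_1 .
$$

Then $\Omega_{ab}(\partial_\rho,\partial_\theta)=\epsilon_{abe}\mathcal J^e$, where $\mathcal J^e=u^2\Theta^{e0}-u^0\Theta^{e2}$. Equations (2.4) become

$$
\begin{aligned}
&\partial_\rho u^0=v-u^1,&&\partial_\rho u^1=-u^0,&&\partial_\rho u^2=\tfrac12(e^\rho P_++e^{-\rho}P_-),\\
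&\partial_\rho v=-\mathcal J^2,&&\partial_\rho P_+=e^{-\rho}(\mathcal J^1-\mathcal J^0),&&\partial_\rho P_-=-e^{\rho}(\mathcal J^0+\mathcal J^1).
\end{aligned}\tag{3.2}
$$

No angular derivative of an unknown occurs here.

**Proposition 3.1.** *For small $\delta$, the solution of (3.2) that equals the hyperboloid at $\rho=\rho_0$ exists for all $\rho\ge\rho_0$. Extended by the hyperboloid, it defines a smooth solution of (1.3) on $\mathbb H$ with matter data (1.5). For every $k$,*

$$
\|h-\gamma\|_{C^k}+\|K-\gamma\|_{C^k}\lesssim\delta,\qquad \|\phi_0\|_{H^k}+\|\phi_1\|_{H^k}\lesssim\delta^{1/2}. \tag{3.3}
$$

*For $\rho\ge\rho_1$, the functions $v,P_\pm$ depend only on $\theta$, and in every $C^k(\mathbb S^1)$*

$$
v=O(\delta),\qquad P_+=1+O(\delta),\qquad P_-=1-m+O(\delta). \tag{3.4}
$$

*Proof.* **Step 1: Inside the layer.** Put $s=\rho-\rho_0$, $U^a=\delta u^a$ and $\Phi_a=\delta\hat\Phi_a$. Then

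$$
\hat\Phi_1=\partial_sf_0,\qquad U^a\hat\Phi_a=\delta\,\partial_\theta f_0,\qquad N^a\hat\Phi_a=f_1 .
$$

Moreover $\mathcal J=\delta\hat{\mathcal J}$, where $\hat{\mathcal J}$ is formed from $U$, $\hat\Phi$ and $G(\delta f_0)$ in the same way as $\mathcal J$. With a prime denoting $\partial_s$, system (3.2) reads

$$
\begin{aligned}
&(U^0)'=\delta v-U^1,&&(U^1)'=-U^0,&&(U^2)'=\tfrac12(e^sP_++\delta^2e^{-s}P_-),\\
&v'=-\delta\hat{\mathcal J}^2,&&P_+'=\delta^2e^{-s}(\hat{\mathcal J}^1-\hat{\mathcal J}^0),&&P_-'=-e^s(\hat{\mathcal J}^0+\hat{\mathcal J}^1).
\end{aligned}
$$

At $s=0$ we have $U^0=U^1=v=0$, $U^2=\frac12(1-\delta^2)$ and $P_\pm=1$. On the set $\{U^2>|U^0|\}$, the right sides are smooth in all variables, including $\delta$ near $0$.

For $\delta=0$ the solution has

$$
U^0=U^1=v=0,\qquad P_+=1,\qquad U^2=\tfrac12e^s,\qquad \hat\Phi=(f_1,\partial_sf_0,0).
$$

For this solution $\hat{\mathcal J}^0+\hat{\mathcal J}^1=\frac12e^s|f_1-\partial_sf_0|^2$, and so $P_-(L,\theta)=1-m(\theta)$.

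By smooth dependence on the parameters $(\delta,\theta)$, for small $\delta$ the solution exists on $[0,L]$ and differs from this one by $O(\delta)$ in every $C^k([0,L]\times\mathbb S^1)$. Since $f$ vanishes near $s=0$, the solution coincides with the hyperboloid there.

**Step 2: Outside the layer.** For $s\ge L$ we have $\mathcal J=0$. Hence $v,P_\pm$ are independent of $s$, which gives (3.4). The remaining equations have the explicit solution

$$
\begin{aligned}
&U^0=-c_+e^s+c_-e^{-s},\qquad U^1=\delta v+c_+e^s+c_-e^{-s},\\
&U^2=\tfrac12(e^sP_+-\delta^2e^{-s}P_-)+c_0 .
\end{aligned}\tag{3.5}
$$

By Step 1, the functions $c_0(\theta),c_\pm(\theta)$ are $O(\delta)$ in every $C^k$. In particular $U^2>|U^0|$ for all $s$.

**Step 3: Proof of (3.3).** Recall that $\delta\sinh\rho=\frac12(e^s-\delta^2e^{-s})$. By Steps 1 and 2, the components of the forms (3.1) in the coframe $(d\rho,\sinh\rho\,d\theta)$ differ from those of the hyperboloid by $O(\delta)$. This holds uniformly on $\{\rho\ge\rho_0\}$, together with all derivatives in $\rho$ and $\theta$. Consequently the same is true of $N-(1,0,0)$.

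The connection coefficients of this coframe are bounded with all derivatives for $\rho\ge1$. Lemma 2.1 therefore gives (1.3) and the first bound in (3.3). The second bound holds because the ring $\{\rho_0\le\rho\le\rho_1\}$ has area $O(\delta^{-1})$. ∎

## 4 Global existence above the hyperboloid

The result of this section involves no weights and no decay of the geometry at infinity.

**Theorem 4.1.** *For $0<\mu<\frac12$ there is $\varepsilon_0>0$ with the following property. Let $(h,K,\phi_0,\phi_1)$ solve (1.3) on $\mathbb H$, with $h,K\in C^k$ and $\phi_0,\phi_1\in H^k$ for all $k$. Assume*

$$
\|h-\gamma\|_{C^5}+\|K-\gamma\|_{C^4}+\|\phi_0\|_{H^5}+\|\phi_1\|_{H^4}\le\varepsilon\le\varepsilon_0 .
$$

*Then (1.1) has a smooth solution $g=-d\tau^2+h_\tau$, $\phi$ on $M_0=[1,\infty)\times\mathbb H$ with these data. With $K_\tau=\frac12\partial_\tau h_\tau$ and $\Phi_a=e_a\phi$,*

$$
|\tau^{-2}h_\tau-\gamma|_\gamma\lesssim\varepsilon,\qquad |\tau K_\tau-h_\tau|_{h_\tau}\lesssim\varepsilon\tau^{-2\mu},\qquad |\phi|+\tau\sum_a|\Phi_a|\lesssim\varepsilon\tau^{-\mu}. \tag{4.1}
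$$

*The level sets of $\tau$ are Cauchy surfaces, and $g$ is future causally geodesically complete. In the vacuum case, so is $\mathbf g$.*

### 4.1 The reduced system

We take $\sigma^0=d\tau$, and require that $\sigma^i,k^i,w$ have no $d\tau$ component. Thus $e_0=\partial_\tau$. Write $\iota$ for contraction with $\partial_\tau$, and put

$$
D_a\Phi_b=e_a\Phi_b-\omega^c{}_b(e_a)\Phi_c+\Gamma(\Phi_a,\Phi_b).
$$

The evolution equations are

$$
\begin{aligned}
&\partial_\tau\sigma^i=k^i,\qquad \partial_\tau k^i=\iota\Omega_{i0},\qquad \partial_\tau w=\iota\Omega_{21},\\
&\partial_\tau\phi=\Phi_0,\qquad D_0\Phi_i=D_i\Phi_0,\qquad D^a\Phi_a=0 .
\end{aligned}\tag{4.2}
$$

The values at $\tau=1$ are given by Lemma 2.1, applied with the frame obtained from $X_1,X_2$ by Gram–Schmidt orthonormalization.

**Lemma 4.2.** *A smooth solution of (4.2) with these initial values solves (1.1).*

*Proof.* Define

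$$
\mathcal A^a=d\sigma^a+\omega^a{}_b\wedge\sigma^b,\qquad \mathcal B^a{}_b=d\omega^a{}_b+\omega^a{}_c\wedge\omega^c{}_b-\Omega^a{}_b,
$$

$$
\mathcal C=d(\Phi_a\sigma^a),\qquad \mathcal Z=d\phi-\Phi_a\sigma^a .
$$

Since $\Gamma$ is symmetric,

$$
\mathcal C=D_a\Phi_b\,\sigma^a\wedge\sigma^b+\Phi_a\mathcal A^a. \tag{4.3}
$$

By (4.2) and (4.3), $\iota$ annihilates all four forms. By Lemma 2.1, they vanish at $\tau=1$. Cartan's formula gives $\partial_\tau\mathcal C=\iota\,d\mathcal C=0$, so $\mathcal C=0$. It then gives $\partial_\tau\mathcal Z=-\iota\,\mathcal C=0$, so $\mathcal Z=0$.

It follows that $D$ is compatible with the target metric, and from (4.3) that $D_a\Phi_b-D_b\Phi_a$ is linear in $\mathcal A$. Hence

$$
D^a\Theta_{ab}=2\langle D^a\Phi_a,\Phi_b\rangle+2\langle\Phi^a,D_a\Phi_b-D_b\Phi_a\rangle
$$

is also linear in $\mathcal A$.

Let $d^\omega$ be the exterior covariant derivative. The symmetry of $\Theta$ gives $\Omega^a{}_b\wedge\sigma^b=0$. The Bianchi identities therefore read

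$$
d^\omega\mathcal A^a=\mathcal B^a{}_b\wedge\sigma^b,
$$

$$
d^\omega\mathcal B_{ab}=-d^\omega\Omega_{ab}=-\epsilon_{abe}D_f\Theta^{ef}\,\sigma^0\wedge\sigma^1\wedge\sigma^2+(\text{terms linear in }\mathcal A).
$$

Applying $\iota$ gives a linear homogeneous system of ordinary differential equations for $(\mathcal A,\mathcal B)$ along each line of $\partial_\tau$. Thus $\mathcal A=\mathcal B=0$, which is the first equation in (1.1). The second one is $D^a\Phi_a=0$. ∎

We now rescale. Put $T=\log\tau$ and

$$
E_i=\tau e_i=X_i+B_i^jX_j,\qquad k^j(E_i)=\delta_{ij}+\kappa_{ij},\qquad W_i=w(E_i),
$$

$$
p=\tau\Phi_0,\qquad q_i=\tau\Phi_i .
$$

Let $\mathcal Q$ denote any quadratic form in $(p,q)$ whose coefficients are smooth functions of $\phi$. Then (4.2) is equivalent to

$$
\partial_TE_i=-\kappa_{ij}E_j,\qquad \partial_T\kappa=-\kappa-\kappa^2+\mathcal Q,\qquad \partial_TW_i=-\kappa_{ij}W_j+\mathcal Q, \tag{4.4}
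$$

$$
\begin{aligned}
&\partial_T\phi=p,\qquad \partial_Tq_i=E_ip-\kappa_{ij}q_j,\\
&\partial_Tp=-p+E_iq_i+W_2q_1-W_1q_2-(\operatorname{tr}\kappa)p+\mathcal Q .
\end{aligned}\tag{4.5}
$$

The flat solution is $B=\kappa=0$, $W=(0,1)$, $\phi=p=q=0$.

System (4.4)–(4.5) is symmetric hyperbolic. We use the standard local theory for such systems [15]: $H^4$ data have a unique solution for a time depending only on their norm, higher regularity persists during that time, and the speed of propagation is finite.

We apply this on unit discs and use the homogeneity of $\mathbb H$. We obtain a solution with bounded derivatives of all orders, which can be continued as long as its $H^4_{\rm ul}$ norm stays bounded and $\phi$ stays small. Regarding (4.5) as a linear system for $(\phi,p,q)$, we see that these functions remain in every $H^k$.

### 4.2 Energy estimates

Set

$$
\mathcal G=\|B\|_{H^4_{\rm ul}}+\|\kappa\|_{H^4_{\rm ul}}+\|W-(0,1)\|_{H^4_{\rm ul}},\qquad \mathcal M=\|\phi\|_{H^5}+\|p\|_{H^4}+\|q\|_{H^4}.
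$$

Initially $\mathcal G+\mathcal M\lesssim\varepsilon$. On an interval $[0,T_*)$ we make the bootstrap assumption

$$
\mathcal G+\mathcal M\le\varepsilon^{1/2}. \tag{4.6}
$$

**Proposition 4.3.** *If $\varepsilon_0$ is small, then (4.6) implies*

$$
\mathcal M\lesssim\varepsilon e^{-\mu T},\qquad \|\kappa\|_{H^4_{\rm ul}}\lesssim\varepsilon e^{-2\mu T},\qquad \mathcal G\lesssim\varepsilon .
$$

*Proof.* **Step 1: The commuted equations.** Let $\tilde\phi=\Lambda\phi$, $\tilde p=\Lambda p$ and $\tilde q=\Lambda q$, where $q$ is regarded as a one-form. By Lemma 4.2, $q_i-X_i\phi=B_i^jX_j\phi$. Hence (2.2) gives

$$
\|\tilde q-d\tilde\phi\|_{L^2}\lesssim\varepsilon^{1/2}\mathcal M. \tag{4.7}
$$

In (4.5), write

$$
E_iq_i+W_2q_1-W_1q_2=\operatorname{div}q+B_i^jX_jq_i+(W_2-1)q_1-W_1q_2,
$$

and apply $\Lambda$. We obtain

$$
\begin{aligned}
&\partial_T\tilde\phi=\tilde p,\qquad \partial_T\tilde q_i=X_i\tilde p+B_i^jX_j\tilde p+R_i,\\
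&\partial_T\tilde p=-\tilde p+\operatorname{div}\tilde q+B_i^jX_j\tilde q_i+R_0 .
\end{aligned}
$$

The remainders $R_a$ contain three kinds of terms:

- $\Lambda$ applied to the undifferentiated products;
- commutators of $\Lambda$ with $B$, applied to first derivatives of $(p,q)$;
- terms coming from $[\Lambda,X_j]$ and from the third order part of $\Lambda$ on one-forms, each of which has a factor of $B$ and at most four derivatives on $(p,q)$.

By (2.2) and (4.6), $\|R_a\|_{L^2}\lesssim\varepsilon^{1/2}\mathcal M$.

**Step 2: Decay of the matter field.** Fix $\nu\in(\mu,\frac12)$, put $\tilde r=\tilde p+\nu\tilde\phi$, and define

$$
\mathcal E=\|\tilde r\|_{L^2}^2+\|\tilde q\|_{L^2}^2-\nu(1-\nu)\|\tilde\phi\|_{L^2}^2 .
$$

Since $4\nu(1-\nu)<1$, the estimates (2.1) and (4.7) show that $\mathcal E\approx\mathcal M^2$.

We differentiate and use $\int(\tilde r\operatorname{div}\tilde q+\tilde q_iX_i\tilde r)=0$. The terms $\int\tilde r\tilde\phi$ cancel, and we find

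$$
\begin{aligned}
\tfrac12\partial_T\mathcal E={}&-\nu\mathcal E-(1-2\nu)\|\tilde r\|_{L^2}^2+\nu\int\tilde q_i(\tilde q_i-X_i\tilde\phi)\\
&+\int B_i^j\big(X_j(\tilde r\tilde q_i)-\nu\tilde q_iX_j\tilde\phi\big)+\int(\tilde rR_0+\tilde q_iR_i).
\end{aligned}
$$

Each of the three integrals is $O(\varepsilon^{1/2}\mathcal M^2)$. For the first this follows from (4.7). For the second we integrate by parts and use $\|B\|_{C^1}\lesssim\varepsilon^{1/2}$. For the third we use Step 1. Therefore

$$
\partial_T\mathcal E\le-2(\nu-C\varepsilon^{1/2})\mathcal E\le-2\mu\mathcal E,
$$

which proves the bound for $\mathcal M$.

**Step 3: The geometry.** By Step 2, $\|\mathcal Q\|_{H^4_{\rm ul}}\lesssim\varepsilon^2e^{-2\mu T}$. The second equation in (4.4) then gives, with all norms in $H^4_{\rm ul}$,

$$
e^T\|\kappa(T)\|\le C\varepsilon+C\int_0^Te^{T'}\big(\varepsilon^{1/2}\|\kappa(T')\|+\varepsilon^2e^{-2\mu T'}\big)\,dT'.
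$$

Once $C\varepsilon^{1/2}<\frac12(1-2\mu)$, Gronwall's inequality yields the bound for $\kappa$. The other two equations in (4.4) now show that $\partial_TB$ and $\partial_TW$ are $O(\varepsilon e^{-2\mu T})$ in $H^4_{\rm ul}$. Integrating in $T$ gives $\mathcal G\lesssim\varepsilon$. ∎

For small $\varepsilon_0$ this improves (4.6). The solution is therefore global, and (4.1) follows from Sobolev's inequality.

### 4.3 Geodesic completeness

We finish the proof of Theorem 4.1. By (4.1), a causal curve parametrized by $\tau$ has $\gamma$-speed at most $C/\tau$. It thus stays in a compact set while $\tau$ is bounded, and the level sets of $\tau$ are Cauchy surfaces.

Along a future directed causal geodesic $c$ we have $\ddot\tau=-K_\tau(\dot c,\dot c)\le0$, because $K_\tau$ is positive. Hence $\dot\tau$ is bounded. On a finite affine interval, $(c,\dot c)$ therefore stays in a compact set, and $c$ can be extended.

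In the vacuum case, put $\zeta=dz+A$, and let $V$ be the lift of $\partial_\tau$ with $\zeta(V)=0$. Then

$$
\tfrac12\mathcal L_V\mathbf g=e^{-2\psi}\big(K_\tau-(\partial_\tau\psi)g\big)+e^{2\psi}\big((\partial_\tau\psi)\zeta^2+\zeta\cdot\iota\,dA\big).
$$

Along a future directed causal geodesic $c$ of $\mathbf g$, the quantities $\sigma^a(\dot c)$ and $\zeta(\dot c)$ are all $O(\dot\tau)$. Moreover $-\mathbf g(\dot c,V)=e^{-2\psi}\dot\tau$. Using $K_\tau\ge0$, (1.2) and (4.1), we obtain

$$
(e^{-2\psi}\dot\tau)^{\textstyle\cdot}=-\tfrac12(\mathcal L_V\mathbf g)(\dot c,\dot c)\le C\varepsilon\tau^{-1-\mu}\dot\tau^2 .
$$

Thus $\frac{d}{d\tau}\log(e^{-2\psi}\dot\tau)\lesssim\tau^{-1-\mu}$. So $\dot\tau$ is again bounded, and we conclude as before. ∎

## 5 Global existence in the exterior region

Let $\Sigma$ be the data set of Proposition 3.1. By (3.3), Theorem 4.1 applies to $\Sigma$ for small $\delta$, with $\varepsilon\lesssim\delta^{1/2}\le\varepsilon_0/2$. We now determine the geometry of its end $\{\rho\ge\rho_1\}$, where $\Omega=0$.

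### 5.1 The holonomy

Identify Minkowski space with the symmetric matrices

$$
X=\begin{pmatrix}X^0+X^1&X^2\\X^2&X^0-X^1\end{pmatrix},\qquad \eta(X,X)=-\det X .
$$

A matrix $\mathsf M\in SL_2(\mathbb R)$ acts isometrically by $X\mapsto\mathsf MX\mathsf M^{\sf T}$. Let $\xi_\pm:\mathbb R\to\mathbb R^2$ solve

$$
\xi_+'=\tfrac12(v\xi_++P_+\xi_-),\qquad \xi_-'=-\tfrac12(P_-\xi_++v\xi_-),\qquad \det(\xi_+,\xi_-)=1. \tag{5.1}
$$

By periodicity, $\xi_\pm(\theta+2\pi)=\mathsf M\xi_\pm(\theta)$ for some $\mathsf M\in SL_2(\mathbb R)$. Changing the initial values conjugates $\mathsf M$. By (3.4), the limit of (5.1) as $\delta\to0$ is (1.6), and so

$$
\operatorname{tr}\mathsf M=\mathcal D(m)+O(\delta). \tag{5.2}
$$

On the universal cover of the end, define an orthonormal frame of Minkowski space by

$$
e_0\pm e_1=2e^{\pm\rho}\xi_\pm\xi_\pm^{\sf T},\qquad e_2=\xi_+\xi_-^{\sf T}+\xi_-\xi_+^{\sf T}.
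$$

From (5.1) and (3.1) we find

$$
d(e_0\pm e_1)=\pm k^1(e_0\pm e_1)+(k^2\pm w)e_2,\qquad de_2=k^2e_0-we_1 .
$$

That is, $de_b=\omega^a{}_be_a$. By (2.3) the form $\sigma^ae_a$ is closed, so it equals $dX$ for some map $X$. This map is a spacelike immersion inducing $(h,K)$. Since $\partial_\rho X=e_1=\partial_\rho e_0$, it has the form

$$
X(\rho,\theta)=X_*(\theta)+e^\rho\xi_+\xi_+^{\sf T}+e^{-\rho}\xi_-\xi_-^{\sf T}. \tag{5.3}
$$

Furthermore,

$$
X(\rho,\theta+2\pi)=\mathsf MX(\rho,\theta)\mathsf M^{\sf T}+\mathrm{const}. \tag{5.4}
$$

**Proposition 5.1.** *Suppose that $\lambda(m)<0$ and $\delta$ is small. Put $\alpha=2\arccos(\frac12\operatorname{tr}\mathsf M)\in(0,2\pi)$. There are $J$ and $r_1$ such that a neighbourhood of infinity in $\Sigma$ is isometric, as a data set, to a spacelike graph*

$$
\{t=Y(r,\vartheta),\ r\ge r_1\},\qquad Y=r+O(1),
$$

*in the cone $g_{\alpha,J}$.*

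*Proof.* **Step 1: The cone angle.** By Lemma 2.2(a) and (5.2), $|\operatorname{tr}\mathsf M|<2$. We may thus choose the initial values in (5.1) so that $\mathsf M$ is a rotation.

Write $\xi_+=|\xi_+|(\cos\beta,\sin\beta)$ with $\beta$ continuous. Then $\beta'=P_+/(2|\xi_+|^2)>0$. The increment $\beta(\theta+2\pi)-\beta(\theta)$ is a positive constant whose cosine is $\frac12\operatorname{tr}\mathsf M$.

Consider the function

$$
y(\theta)=\det(\xi_+(0),\xi_+(\theta))=|\xi_+(0)|\,|\xi_+(\theta)|\sin(\beta(\theta)-\beta(0)).
$$

It does not depend on the initial values in (5.1). As $\delta\to0$, it converges in $C^1[0,2\pi]$ to the solution of (1.6) with $y(0)=0$ and $y'(0)=\frac12$. By Lemma 2.2(b), it has no zero in $(0,2\pi]$ when $\delta$ is small. The increment of $\beta$ is therefore less than $\pi$, and so it equals $\alpha/2$.

**Step 2: The graph.** The linear part of (5.4) is the rotation by $\alpha\notin2\pi\mathbb Z$ in the $(X^1,X^2)$ plane. After a spatial translation, (5.4) takes the form

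$$
X^0\mapsto X^0+2\pi J,\qquad X^1+iX^2\mapsto e^{i\alpha}(X^1+iX^2).
$$

The matrix $\xi_+\xi_+^{\sf T}$ corresponds to the vector $\frac12|\xi_+|^2(1,\cos2\beta,\sin2\beta)$. Introduce coordinates by

$$
X^1+iX^2=re^{i\alpha\vartheta/2\pi},\qquad X^0=t+J\vartheta .
$$

In these coordinates the Minkowski metric is $g_{\alpha,J}$. By (5.3), as $\rho\to\infty$,

$$
\log r=\rho+\log\big(\tfrac12|\xi_+|^2\big)+O(e^{-\rho}),\qquad \vartheta=\frac{4\pi\beta}{\alpha}+O(e^{-\rho}),\qquad t=r+O(1).
$$

The first two expansions also hold in $C^1$.

By Step 1, the functions $t$, $r$ and $\vartheta-\theta$ are $2\pi$-periodic in $\theta$, and $\theta\mapsto4\pi\beta(\theta)/\alpha$ is a diffeomorphism of $\mathbb S^1$. The map $(\rho,\theta)\mapsto(\log r,\vartheta)$ is thus $C^1$-asymptotic to a diffeomorphism of the cylinder that commutes with translations in the first variable. Hence it is a diffeomorphism between neighbourhoods of infinity. ∎

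### 5.2 The asymptotically flat development

**Theorem 5.2.** *In the situation of Proposition 5.1, $\Sigma$ can be modified outside any given compact set into an asymptotically flat data set $S$ with deficit angle $2\pi-\alpha$. The maximal globally hyperbolic development of $S$ is future causally geodesically complete. In the vacuum case, so is the metric (1.2).*

*Proof.* **Step 1: The slice.** Enlarge $r_1$ so that the graph avoids the pulse and the given compact set, and so that $r_1\ge4\pi|J|/\alpha$. A graph $t=Z(r,\vartheta)$ is spacelike if and only if

$$
(\partial_rZ)^2+\Big(\frac{2\pi}{\alpha r}\Big)^2(\partial_\vartheta Z+J)^2<1 .
$$

This condition is convex in $dZ$. On $\{r\ge r_1\}$ it holds for $dZ=dY$ and for $dZ=0$.

Choose $t_1>\max\{Y:r_1\le r\le r_1+1\}$. Let $\chi$ be smooth with $0\le\chi'\le1$, with $\chi(t)=t$ for $t\le t_1$, and with $\chi$ constant for $t\ge t_1+1$. By convexity, the graph of $Z=\chi(Y)$ is spacelike. We have $Z\le Y$ everywhere and $Z=Y$ for $r\le r_1+1$. Since $Y\to\infty$, the function $Z$ is constant for large $r$.

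Replacing the graph of $Y$ by the graph of $Z$, with the induced data, gives the asymptotically flat data set $S$.

**Step 2: The spacetime.** Let $M_0$ be the development of $\Sigma$ from Theorem 4.1. Let

$$
\mathcal W=\{r\ge r_1,\ Z\le t\le Y\},
$$

with metric $g_{\alpha,J}$ and $\phi=0$. Attach $\mathcal W$ to $M_0$ along the graph of $Y$.

By local uniqueness for (4.2), near each point of the graph with $r>r_1$, the solution on $M_0$ coincides with the cone written in Gaussian coordinates. The union $M^+=M_0\cup\mathcal W$ is therefore a smooth solution of (1.1), with boundary $S$.

On $\{r\ge r_1\}$, the functions $t$, $t-Y$ and $t-Z$ increase strictly along future directed causal curves. By the choice of $r_1$, such curves satisfy

$$
\dot r^2+\Big(\frac{\alpha r}{2\pi}\Big)^2\dot\vartheta^2\le4\dot t^2 .
$$

A past inextendible causal curve in $M_0$ reaches $\Sigma$. If it continues into $\mathcal W$, it cannot return to $\Sigma$. Since $t$ is bounded below on $\mathcal W$, a past inextendible causal curve in $\mathcal W$ stays in a compact set and ends on $S$. Thus $M^+$ is a globally hyperbolic future development of $S$.

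**Step 3: Completeness.** In $\mathcal W$, a future directed causal geodesic lifts to a straight line in Minkowski space, and it cannot leave through $S$. Either it stays in $\mathcal W$ for all affine time, or it enters $M_0$, where it is complete by Theorem 4.1.

In the vacuum case $M^+$ is contractible, so (1.2) is globally defined. On $\mathcal W\times\mathbb R$ we have $\psi=0$ and $dA=0$, so $\mathbf g$ is locally the flat product. The same alternative therefore applies to geodesics of $\mathbf g$.

Finally, $M^+$ embeds in the maximal globally hyperbolic development of $S$ [6]. Every point to the future of $S$ in that development lies on a timelike geodesic issuing from $S$. This geodesic is already complete in $M^+$. Hence $M^+$ is the whole future of $S$. ∎

### 5.3 Proof of the main results

*Proof of Theorem 1.1.* Part (i) follows from Proposition 3.1 and Theorem 4.1. Part (ii) follows from Theorem 5.2 and (5.2).

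For (iii), Lemma 2.2(a) and (5.2) give $\operatorname{tr}\mathsf M>2$ for small $\delta$. The holonomy of $\omega$ around $\{\rho=\rho_1\}$ is then a nontrivial boost. For any modification with $\phi_0=\phi_1=0$ outside this circle, the connection is flat there by Lemma 2.1. Its holonomy around a large circle is thus also a nontrivial boost. But the linear holonomy of a cone (1.4) is a rotation. ∎

*Proof of Corollary 1.2.* (a) The function $c\mapsto\lambda(c^2m)$ is continuous and strictly increasing, and equals $-\frac14$ at $c=0$. By Lemma 2.2(c) it vanishes at some $c_*>0$. Since $\mathcal D(0)=-2$ and $\mathcal D(c_*^2m)=2$, the limiting angle $2\arccos(\frac12\mathcal D(c^2m))$ takes every value in $(0,2\pi)$ for $c\in(0,c_*)$.

Choose a compact subinterval of $(0,c_*)$ at whose endpoints this angle lies on opposite sides of the prescribed $\alpha$. All our estimates are uniform on this interval, and for fixed $\delta$ the matrix $\mathsf M$ depends continuously on $c$. The intermediate value theorem gives the claim.

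(b) On $\{\rho_2\le\rho\le\rho_2+2\}$, represent the perturbed data by forms as in Lemma 2.1. Apply the Lorentz transformation that takes the adapted frame of $\Sigma$ back to (3.1). We obtain a solution of (2.3) with $\Omega=0$ that is close to (3.1).

Using a cutoff, change its $d\rho$ components so that they are unchanged for $\rho\le\rho_2+1$ and equal those of (3.1) for $\rho\ge\rho_2+2$. With the $d\rho$ components prescribed, (2.3) is a linear system of ordinary differential equations in $\rho$ for the $d\theta$ components. We solve it outward from $\rho=\rho_2$.

The solution agrees with the perturbed data for $\rho\le\rho_2+1$, and it is close to (3.1) up to $\rho=\rho_2+2$. Beyond that circle it has the form (3.1), (3.5), with $v,P_\pm,c_0,c_\pm$ close to their original values. The extended data therefore satisfy the hypothesis of Theorem 4.1.

The proofs of Proposition 5.1 and Theorem 5.2 used only this form of the end and three open conditions: $P_+>0$, $|\operatorname{tr}\mathsf M|<2$, and the absence of zeros of $y$ in $(0,2\pi]$. They apply without change. ∎

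## References

[1] L. Andersson, N. Gudapati, J. Szeftel, Global regularity for the 2+1 dimensional equivariant Einstein-wave map system, Ann. PDE 3 (2017); arXiv:1501.00616.

[2] A. Ashtekar, J. Bičák, B. G. Schmidt, Asymptotic structure of symmetry reduced general relativity, Phys. Rev. D 55 (1997); arXiv:gr-qc/9608042.

[3] A. Ashtekar, M. Varadarajan, A striking property of the gravitational Hamiltonian, Phys. Rev. D 50 (1994).

[4] B. K. Berger, P. T. Chruściel, V. Moncrief, On "asymptotically flat" space-times with $G_2$-invariant Cauchy surfaces, Ann. Physics 237 (1995).

[5] Y. Choquet-Bruhat, Future complete $U(1)$ symmetric Einsteinian spacetimes, the unpolarized case, arXiv:gr-qc/0305060.

[6] Y. Choquet-Bruhat, R. Geroch, Global aspects of the Cauchy problem in general relativity, Comm. Math. Phys. 14 (1969).

[7] Y. Choquet-Bruhat, V. Moncrief, Future global in time Einsteinian spacetimes with $U(1)$ isometry group, Ann. Henri Poincaré 2 (2001).

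[8] D. Christodoulou, The Formation of Black Holes in General Relativity, EMS, 2009.

[9] P. T. Chruściel, R. Wutte, Gluing-at-infinity of two-dimensional asymptotically locally hyperbolic manifolds, arXiv:2401.04048.

[10] S. Deser, R. Jackiw, G. 't Hooft, Three-dimensional Einstein gravity: dynamics of flat space, Ann. Physics 152 (1984).

[11] B. Ding, S. Dong, G. Xu, Global smooth solutions to 2D semilinear wave equations with large data, arXiv:2312.08018.

[12] B. Ding, Z. Xin, H. Yin, Global smooth solutions to 4D quasilinear wave equations with short pulse initial data, arXiv:2308.12511.

[13] H. Friedrich, Hyperbolic reductions for Einstein's equations, Class. Quantum Grav. 13 (1996).

[14] C. Huneau, Stability of Minkowski space-time with a translation space-like Killing field, Ann. PDE 4 (2018); arXiv:1511.07002.

[15] T. Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems, Arch. Ration. Mech. Anal. 58 (1975).

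[16] S. Klainerman, Global existence of small amplitude solutions to nonlinear Klein–Gordon equations in four space-time dimensions, Comm. Pure Appl. Math. 38 (1985).

[17] J. Luk, S.-J. Oh, Global nonlinear stability of large dispersive solutions to the Einstein equations, Ann. Henri Poincaré 23 (2022).

[18] W. Magnus, S. Winkler, Hill's Equation, Interscience, 1966.

[19] S. Miao, L. Pei, P. Yu, On classical global solutions of nonlinear wave equations with large data, Int. Math. Res. Not. (2019).

[20] V. Moncrief, Reduction of Einstein's equations for vacuum space-times with spacelike $U(1)$ isometry groups, Ann. Physics 167 (1986).

[21] J. Wang, W. Yuan, Global stability of the open Milne spacetime, arXiv:2307.04405.

[22] E. Witten, 2+1 dimensional gravity as an exactly soluble system, Nuclear Phys. B 311 (1988).
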